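\documentclass[12pt]{amsbook}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\numberwithin{equation}{chapter}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hol}{Hol}

\begin{document}
\frontmatter
\title{Singular Connections with Small Holonomy and the Unknotting Number of Powers of a Braid.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
\mainmatter

\chapter*{Introduction.}

This paper uses connections which are singular along a knot to bound the unknotting number $u$ of the closures of the powers of a braid.

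In his thesis \cite{G}, G\'erard began to construct a Floer theory for the singular connections of Kronheimer and Mrowka \cite{KM1}, with an arbitrary holonomy parameter $\alpha\in(0,\frac12)$. He closed by proposing that Floer's treatment of surgery, applied to crossing circles, might give information on $u$. The Floer groups were later constructed for $\alpha=\frac14$ in \cite{KM3}, and for other rational $\alpha$ by Echeverria \cite{E} and Imori \cite{I}. Imori showed that for knots in $S^3$ his complexes are determined by the Levine--Tristram signature, once the Chern--Simons filtration is forgotten. That filtration has been used to study homology cobordism \cite{Da,NST}, clasp numbers \cite{DS}, and the signs occurring in an unknotting sequence \cite{IPT}. We will use it with a parameter $\alpha$ which tends to zero as the knot grows.

Let $\beta$ be a braid on $\ell\ge2$ strands whose closure is a knot. For $n$ prime to $\ell$, the closure $K_n$ of $\beta^n$ is again a knot. We write $a_2$ for the coefficient of $z^2$ in the Conway polynomial.

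\begin{mainthm}
\textup{(i)} Suppose that $24\,a_2(K_1)+\ell^2\neq1$. Then there is a constant $\kappa>0$ such that
$$
u(K_n)\ \ge\ \kappa\sqrt n
$$
for all sufficiently large $n$ prime to $\ell$.

\textup{(ii)} Suppose that two components of the closure of $\beta^\ell$ have non-zero linking number. Then there is a constant $\kappa>0$ such that $u(K_n)\ge\kappa n$ for all sufficiently large $n$ prime to $\ell$.
\end{mainthm}

The hypothesis of (i) holds for every $\beta$ when $\ell$ is divisible by $2$ or $3$. For any other $\ell$, it excludes a single value of $a_2$. It also holds whenever $K_1$ is the unknot. This is the case for $\beta=\sigma_1\sigma_2^{-1}\sigma_3\cdots\sigma_{\ell-1}^{\pm1}$, where $K_n$ is the Turk's head, or weaving, knot $Th(\ell,n)$.

\begin{maincor}
For each $\ell\geq 2$, the unknotting number of the Turk's head knot $Th(\ell,n)$ tends to infinity with $n$, at least as fast as a multiple of $\sqrt n$.
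\end{maincor}

The order of growth in (ii) is optimal, because $K_n$ has a diagram with $O(n)$ crossings. When $\beta$ has non-zero exponent sum, linear growth already follows from the signature estimates of Gambaudo and Ghys \cite{GG}. The theorem is of interest when the signatures give nothing. For odd $\ell$, for instance, the knots $Th(\ell,n)$ are alternating and amphichiral (see the survey \cite{DPS}). Their Levine--Tristram signatures and their invariants $\tau$ and $s$ therefore vanish. The torsion order of \cite{AE} is at most $1$, and the Nakanishi index is less than $\ell$. We know of no earlier proof that their unknotting numbers are unbounded.

Chapter 1 contains the gauge theory. By an idea of Floer \cite{BD}, also exploited in \cite{KM2}, a surgery can be imitated by a holonomy perturbation. For a crossing change, this perturbation has size $O(\alpha^2)$. A cluster of critical values which is isolated on a larger scale, and which carries non-zero Floer homology, then forces $u$ to be large. This is the stability argument familiar from Hofer geometry \cite{U}. We detect the homology of a cluster by the trace of a symmetry of the knot. Cyclic symmetries were combined with gaps in an action spectrum, for a different purpose, by Polterovich and Shelukhin \cite{PS}.

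In chapter 2, flat connections are described as fixed points of the braid acting on $(S^2)^\ell$, following Lin \cite{L}. Their Chern--Simons invariants become symplectic areas. We then compute the first non-trivial term of the braid action as $\alpha\to0$.

In chapter 3, we take $\alpha$ of order $n^{-1/2}$ or $n^{-1}$. The action of $\beta^n$ converges, and the critical values gather into finitely many clusters, separated by distances of order $\alpha$. One cluster contains exactly one connection invariant under the rotational symmetry of $K_n$. This gives a lower bound of order $\alpha/\alpha^2$.

A short afterword lists the cases which remain open.

\chapter{Crossing Changes and Critical Values.}

This chapter proves a lower bound for the unknotting number of a symmetric knot in terms of the critical values of its Chern--Simons functional (theorem \ref{T:gap}). The first section lists the analytical facts that we use. The next two sections construct two perturbations, one from an unknotting sequence and one adapted to the symmetry. The last section compares them.

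\section{Set-up.}

We identify $SU(2)$ with the unit quaternions and $S^2$ with the unit imaginary quaternions. Fix an integer $M\ge3$ and put
$$
\alpha=\frac1{2M},\qquad \theta=2\pi\alpha=\frac\pi M.
$$
Let $K\subset S^3$ be an oriented knot. Give $S^3$ an orbifold metric with cone angle $2\pi/\nu$ along $K$, where $\nu$ is a large multiple of $M$. Let $\cB$ be the space of gauge equivalence classes of singular $SU(2)$ connections with holonomy parameter $\alpha$, and let $\cB^*$ be the Hilbert manifold of irreducible classes.

The Chern--Simons functional has differential
$$
d\cs_A(a)=\frac1{4\pi^2}\int\tr(F_A\wedge a),
$$
and we normalize it to vanish at the abelian flat connection. Gauge transformations change it by elements of $\Z+2\alpha\Z$. For our choice of $\alpha$, it is therefore a function
$$
\cs:\cB\longrightarrow\R/2\alpha\Z .
$$

A \emph{cylinder function} is a function $A\mapsto\int_{D^2}\chi(\Hol_z A)\,\mu$. Here $\Hol_zA$ is the holonomy around a finite collection of loops in $S^3\setminus K$ with a common base point, depending on $z\in D^2$. The function $\chi$ is smooth and conjugation invariant, and $\mu$ is a non-negative compactly supported $2$--form of integral $1$. Our perturbations belong to the Banach space spanned by cylinder functions in \cite[\S3]{KM3}. We will also add a smooth function $\Phi(w_1,\dots,w_N)$ of finitely many cylinder functions. Its gradient is a combination of the gradients of the $w_i$ with bounded smooth coefficients, so the same estimates apply to it.

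The following facts are standard. See \cite{KM1}, \cite[\S3]{KM3} and \cite[\S\S2--3]{I}, and \cite{Do} for the non-singular case. None of them uses monotonicity.

\begin{enumerate}
\item[(F1)] The critical points of $\cs$ are the conjugacy classes of representations $\rho:\pi_1(S^3\setminus K)\to SU(2)$ which send a meridian $m_K$ to an element $e^{\theta x}$ with $x\in S^2$. The kernel of the Hessian at $\rho$ is naturally
$$
\mathcal H_\rho=\ker\bigl(H^1(S^3\setminus K;\mathrm{ad}\,\rho)\to H^1(m_K;\mathrm{ad}\,\rho)\bigr);
$$
compare \cite[chapter 2]{G}.

\item[(F2)] Cylinder functions separate points and tangent vectors of $\cB^*$. If perturbations $p_j$ converge to $p$, then any sequence of critical points of $\cs+p_j$ has a subsequence converging to a critical point of $\cs+p$.

\item[(F3)] Let $L_t=\cs+p_t$, where $p_t$ is independent of $t$ near each end of $\R$. Consider the downward gradient flow of $L_t$, which is a perturbed anti-self-duality equation. Its spaces of solutions between non-degenerate irreducible critical points become regular after an arbitrarily small further perturbation, which can be taken independent of $t$ if $p_t$ is. The same holds for one-parameter families of time-dependent equations. The usual gluing theorem holds at such critical points.

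\item[(F4)] On a finite cylinder, a sequence of solutions along which the drop of $L_t$ is bounded has a subsequence which converges in the interior, away from finitely many bubble points. If a bubble occurs between two slices, then the drop of the limit between those slices is smaller than the limit of the drops. The difference lies in $\Z+2\alpha\Z$, so here it is at least $2\alpha$.
\end{enumerate}

\section{The perturbation defined by an unknotting sequence.}

\begin{lemma}\label{L:surgery}
There is a finite sum $f$ of cylinder functions, with
$$
\sup f-\inf f\le5\alpha^2u(K),
$$
such that $f$ vanishes at the abelian flat connection and $\cs+f$ has no other critical point.
\end{lemma}

\begin{proof}
Put $u=u(K)$. Choose disjoint discs, each meeting $K$ twice with opposite signs, such that suitable $\pm1$ surgeries on their boundaries $O_1,\dots,O_u$ turn $K$ into the unknot. Parametrize a thin tube around each $O_j$ as $S^1\times D^2$, using the framing given by the disc.

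Regard a class function on $SU(2)$ as a function of the angle $s\in[0,\pi]$ of $e^{sx}$. Choose a smooth class function $\chi$ with
$$
\chi(s)=\frac{s^2}{4\pi^2}\quad\text{for } s\le2\theta,\qquad 0\le\chi\le5\alpha^2 .
$$
This is possible because $(2\theta)^2/4\pi^2=4\alpha^2$ and $2\theta<\pi$. Let $f_j$ be the cylinder function defined by $\chi$ and the $j$th tube, and let $f=\sum\epsilon_jf_j$, with signs $\epsilon_j$ to be chosen. The stated bound on $f$ is clear.

We use Floer's description of the critical points of such a functional \cite{BD,KM2}. A critical point $A$ is flat outside the tubes. Within the $j$th tube, the holonomies around the circles $S^1\times\{z\}$ all have the same angle $s_j$. The longitude and the meridian of the boundary of that tube have holonomies
$$
e^{s_jy}\qquad\text{and}\qquad e^{\pm2\pi^2\epsilon_j\chi'(s_j)\,y}
$$
for some $y\in S^2$, with a sign fixed by the orientation conventions. The factor $2\pi^2$ comes from the formula for $d\cs$ and from $\tr(y^2)=-2$.

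The longitude bounds a twice-punctured disc in the flat region. Its holonomy is thus a product of two elements of angle $\theta$, so that $s_j\le2\theta$ and $2\pi^2\chi'(s_j)=s_j$. Hence the meridian has the same holonomy as the longitude or its inverse, according to the sign $\epsilon_j$. Choose $\epsilon_j$ so that this is the relation imposed by the surgery.

The holonomy of $A$ outside the tubes now factors through the group of the unknot, and so it is abelian. The longitudes of the tubes are null-homologous in that region, which gives $s_j=0$ for all $j$. It follows that $f$ and its gradient vanish at $A$, and that $A$ is the abelian flat connection.
\end{proof}

\section{Invariant perturbations.}

Suppose now that a finite cyclic group $\Gamma$ acts smoothly on $(S^3,K)$, preserving both orientations. We choose the metric and the model singular connection to be invariant. Then $\Gamma$ acts on $\cB$ and preserves $\cs$.

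Let $a\in\R$ and $\delta>0$, and put $I=[a-3\delta,a+3\delta]$. Let $Z$ be the set of flat connections whose Chern--Simons invariant lies in $I$ modulo $2\alpha$. We say that $(a,\delta)$ is a \emph{good window} if the following conditions hold.
\begin{enumerate}
\item[(W1)] The interval $I$ contains no multiple of $2\alpha$.
\item[(W2)] Every critical value of $\cs$ in $I$ lies in $(a-\delta,a+\delta)$.
\item[(W3)] Exactly one point $\rho$ of $Z$ is fixed by $\Gamma$, and $\mathcal H_\rho^\Gamma=0$.
\end{enumerate}
By (W1), we have $6\delta<2\alpha$, and the compact set $Z$ lies in $\cB^*$. No non-degeneracy is assumed at the other points of $Z$.

\begin{lemma}\label{L:invariant}
Given a good window, there are arbitrarily small $\Gamma$--invariant perturbations $p$ such that the critical points of $\cs+p$ with values in $I$ are non-degenerate, and exactly one of them is fixed by $\Gamma$.
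\end{lemma}

\begin{proof}
For small $p$, these critical points lie near $Z$, by (F2). Condition (W3) and the implicit function theorem on the fixed set of $\Gamma$ show that exactly one of them is fixed. It remains to achieve non-degeneracy. We reduce to finite dimensions and follow Wasserman's construction of invariant Morse functions \cite{W}.

By (F2) and compactness, there is a map $w=(w_1,\dots,w_N)$, made of cylinder functions, which is injective on $Z$ and whose derivative is injective on the kernel of the Hessian at each point of $Z$. After adding translates, we may assume that $\Gamma$ permutes the $w_i$. Near $Z\times\{0\}$, the set
$$
\Lambda=\Bigl\{(A,y)\in\cB^*\times\R^N\ \Big|\ d\cs+\sum y_i\,dw_i=0\text{ at }A\Bigr\}
$$
is a manifold of dimension $N$, because the gradients of the $w_i$ span the cokernel of the Hessian. The map $(w,y)$ embeds it equivariantly in $\R^N\times\R^N$. It is Lagrangian there, since $\sum y_i\,dw_i=-d\cs$ on $\Lambda$.

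For a small function $\Phi$ on $\R^N$, the critical points of $\cs+\Phi\circ w$ near $Z$ are the intersections of $\Lambda$ with the graph of $d\Phi$. Non-degeneracy means transversality. If $\Phi$ is invariant, an intersection point has the same stabilizer as its $w$--coordinate.

List the subgroups of $\Gamma$ by decreasing order, and let $H$ be one of them. Suppose that transversality holds at all intersection points whose stabilizer comes before $H$. These points are finite in number and isolated, and the property survives small changes of $\Phi$. The remaining $H$--fixed intersection points form a compact set and have stabilizer exactly $H$. Near such a point, a $\Gamma$--invariant function may be any $H$--invariant function. By Sard's theorem, a small invariant change of $\Phi$ therefore makes the $H$--fixed parts of the two Lagrangians transverse inside $(\R^N\times\R^N)^H$.

There are now finitely many intersection points with stabilizer $H$. Near each of them, add to $\Phi$ the function $\varepsilon\operatorname{dist}(w,(\R^N)^H)^2$, cut off invariantly. This leaves the $H$--fixed part of the graph unchanged. In the complementary directions, it adds $2\varepsilon$ times the identity to the Hessian $S$ of $\Phi$. A given Lagrangian subspace is transverse to the graph of $S+2\varepsilon$ for all but finitely many $\varepsilon$, so this completes the inductive step. We take $p=\Phi\circ w$.
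\end{proof}

\section{The gap theorem.}

\begin{thm}\label{T:gap}
If $(a,\delta)$ is a good window, then $5\alpha^2u(K)\ge\delta$.
\end{thm}

\begin{proof}
Suppose not. The function $f$ of lemma \ref{L:surgery} then takes the value $0$ and satisfies $\sup f-\inf f<\delta$. By (W1), $\cs+f$ has no critical value in $I$.

Choose $p$ as in lemma \ref{L:invariant}. Then choose a much smaller perturbation $q$, not necessarily invariant, which makes the relevant trajectories of $L=\cs+p+q$ regular. By (F2), we may assume that $L+f$ has no critical value in $I$, and that those of $L$ in $I$ lie in $(a-\delta,a+\delta)$. The corresponding critical points of $L$ are identified with those of $\cs+p$ by the implicit function theorem. Let $C$ be the vector space over $\mathbb F_2$ which they generate.

We will only count solutions between generators along which the functional has a real lift that begins and ends in $(a-\delta,a+\delta)$.

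\emph{Compactness.} Let $L_t=L+\lambda(t)f$, where the compactly supported function $\lambda:\R\to[0,1]$ first increases and then decreases. The case $\lambda=0$ is allowed. Along a solution,
$$
\frac d{dt}L_t(A(t))=-\|\nabla L_t\|^2+\lambda'(t)f(A(t)).
$$
The integral of the last term over any interval is at most $\sup f-\inf f<\delta$. Along the solutions that we count, the lift of $L_t$ therefore stays in $(a-2\delta,a+2\delta)$, and
\begin{equation}\label{E:energy}
\int_\R\|\nabla L_t\|^2\,dt<3\delta .
\end{equation}
These bounds survive the small perturbations of (F3).

The drop of $L_t$ between two slices is at most $4\delta$ for our solutions, and it is at least $-\delta$ for any solution. Since $5\delta<2\alpha$, (F4) excludes bubbling. A sequence of our solutions can break only at critical points of $L$ with values in $[a-2\delta,a+2\delta]$. These are generators of $C$, so they are irreducible and non-degenerate.

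The usual constructions of Floer theory thus apply. Counting trajectories of $L$ of index one, up to translation, defines $\partial:C\to C$ with $\partial^2=0$. Each $\lambda$ defines a chain map $C\to C$, and a path of such functions defines a chain homotopy.

\emph{The complex is acyclic.} The chain map for $\lambda=0$ is the identity. Now let $\lambda=1$ on $[-R,R]$. Suppose that there are solutions for arbitrarily large $R$. By \eqref{E:energy}, we can find unit intervals in $[-R,R]$ on which the integral of $\|\nabla(L+f)\|^2$ tends to zero. There is no bubbling, so in the limit we get a critical point of $L+f$ with value in $I$. No such point exists. For large $R$, the chain map is therefore zero. Hence the identity is null-homotopic, and $\ker\partial=\im\partial$.

A chain map $\Theta:C\to C$ preserves $\ker\partial$, and $\partial$ identifies its action on $C/\ker\partial$ with its action on $\im\partial=\ker\partial$. As we work over $\mathbb F_2$, it follows that
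\begin{equation}\label{E:trace}
\tr\Theta=0.
\end{equation}

\emph{The symmetry.} Let $\gamma$ generate $\Gamma$. It gives an isomorphism $\gamma_*$ from the complex of $\cs+p+q$ to that of $\cs+p+\gamma q$, which permutes the critical points of $\cs+p$. Interpolation from $\gamma q$ to $q$ gives a continuation map $\Psi$ back to the first complex.

Let $b,b'$ be generators at which $\cs+p$ has the same value. As $q\to0$, with $p$ fixed, the solutions counted by $\Psi$ from $b$ to $b'$ have energy tending to zero, so they converge to a constant trajectory. For small $q$, there are thus no such solutions if $b\ne b'$. If $b=b'$, there is exactly one, because the constant trajectory at a non-degenerate irreducible critical point is regular.

Since $b$ and $\gamma b$ have the same value, the diagonal entry of $\Psi\gamma_*$ at $b$ is $1$ when $\gamma b=b$, and $0$ otherwise. By lemma \ref{L:invariant}, we get $\tr(\Psi\gamma_*)=1$. This contradicts \eqref{E:trace}.
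\end{proof}

\chapter{Flat Connections on Closed Braids.}

This chapter translates the data of theorem \ref{T:gap} into finite-dimensional terms. The first section describes the flat connections on $K_n$ and the action of the symmetry. The second expresses their Chern--Simons invariants as areas. The third studies the limit $\theta\to0$, and is the only place where the hypotheses of the main theorem enter.

\section{Set-up.}

Let $X=(S^2)^\ell$, with the diagonal action of $SO(3)$, and let $D\subset X$ be the diagonal. Fix $e\in S^2$ and put $o=(e,\dots,e)$. We write $R(s)$ for the rotation through the angle $s$ about $e$, and $Y$ for the vector field on $X$ which generates these rotations.

For real $\theta$, Artin's action of the braid group on the tuples $(e^{\theta x_1},\dots,e^{\theta x_\ell})$ is given on $X$ by
\begin{equation}\label{E:artin}
\sigma_i:\ (x_i,x_{i+1})\longmapsto(e^{\theta x_i}x_{i+1}e^{-\theta x_i},\ x_i).
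\end{equation}
Let $\beta_\theta:X\to X$ be the map defined by $\beta$. It is real analytic in $(\theta,x)$, commutes with $SO(3)$, fixes $D$ pointwise, and preserves the product $e^{\theta x_1}\cdots e^{\theta x_\ell}$. At $\theta=0$, it permutes the factors by an $\ell$--cycle. After conjugating $\beta$, we may assume that $\beta_0$ is the shift
$$
c(x_1,\dots,x_\ell)=(x_2,\dots,x_\ell,x_1).
$$

Take $\theta=\pi/M$. By Artin's presentation of the knot group \cite[theorem 2.2]{B}, the flat connections on $K_n$ are the points of $\Fix(\beta_\theta^n)/SO(3)$, as in \cite{L}. The irreducible ones come from the points $x$ whose entries are not collinear. Such a point has trivial stabilizer in $SO(3)$. The same presentation identifies the space in (F1) as
\begin{equation}\label{E:hessian}
\mathcal H_x=\ker(d_x\beta_\theta^n-1)\,/\,\mathfrak{so}(3)\,x .
\end{equation}

The group $\Gamma=\Z/n$ acts on $(S^3,K_n)$ by rotation about the braid axis. One of its generators acts on $\Fix(\beta^n_\theta)$ as $\beta_\theta$.

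\begin{lemma}\label{L:fixed}
An irreducible class $[x]$ is fixed by $\Gamma$ if and only if $\beta_\theta x=Rx$ for a rotation $R$ with $R^n=1$. In that case, if $\ker(d_x(R^{-1}\beta_\theta)-1)$ is contained in $\mathfrak{so}(3)\,x$, then $\mathcal H_x^\Gamma=0$.
\end{lemma}

\begin{proof}
The class is fixed exactly when $\beta_\theta x=Rx$ for some $R$. Then $R^nx=\beta_\theta^nx=x$, which forces $R^n=1$. The generator of $\Gamma$ acts on \eqref{E:hessian} through $d_x(R^{-1}\beta_\theta)$. This map has finite order on $\ker(d_x\beta^n_\theta-1)$. By averaging, every invariant class has an invariant representative.
\end{proof}

\section{The Chern--Simons invariant as an area.}

Let $F:X\to X$ be a diffeomorphism fixing $o$, and let $x\in\Fix(F)$. Choose a path $\eta$ from $o$ to $x$. A \emph{spanning disc} for $(F,x)$ is a homotopy from $\eta$ to $F\circ\eta$ with fixed end points. One exists because $X$ is simply connected.

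The forms in the next proposition are those of Jeffrey's extended moduli spaces \cite{J}. We include a proof because we need their behavior at $\theta=0$.

\begin{prop}\label{P:area}
There is a smooth family of $2$--forms $\omega_\theta$ on $X$, defined for small $\theta\ge0$, with the following properties.
\begin{enumerate}
\item The form $\omega_0$ is the sum of the area forms of the factors, for one of the two orientations of $S^2$.
\item The map $\beta_\theta$ preserves $\omega_\theta$.
\item If $\theta=\pi/M$, $x\in\Fix(\beta^n_\theta)$, and $E$ is a spanning disc for $(\beta_\theta^n,x)$, then
$$
\frac{4\pi^2}\theta\cs(x)\equiv\int_E\omega_\theta\pmod{4\pi}.
$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Sigma$ be the disc with $\ell$ punctures. We write $\phi$ for a polar angle near a puncture or near the boundary. Consider the flat connections on $\Sigma$ which equal $-\alpha e\,d\phi$ near each puncture, and $\xi\,d\phi$ near the boundary for some small constant $\xi\in\mathfrak{su}(2)$. Let $\cG$ consist of the gauge transformations which are the identity near the boundary, and are constants commuting with $e$ near the punctures. For small $\theta>0$, holonomy identifies the quotient by $\cG$ with $X$. Indeed, $\xi$ is determined by the logarithm of $e^{\theta x_1}\cdots e^{\theta x_\ell}$.

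By Stokes's theorem, the form
$$
\Omega(b_1,b_2)=\frac1{4\pi^2}\int_\Sigma\tr(b_1\wedge b_2)
$$
descends to $X$. Represent $\beta$ by a diffeomorphism of the disc which is the identity near the boundary and a translation near each puncture. This shows that $\beta_\theta$ preserves $\Omega$. We will take $\omega_\theta=\pm4\pi^2\Omega/\theta$, with the sign fixed below.

For $x\in X$, there is a flat connection $A=A(\theta,x)$ with the corresponding holonomy, which equals $-\alpha x_i\,d\phi$ near the $i$th puncture and $\xi\,d\phi$ near the boundary. It can be chosen smooth in $(\theta,x)$ and zero at $\theta=0$. To construct it, use frames with these connection forms near the punctures and the boundary, and parallel frames on finitely many contractible sets covering the rest. The transition functions can be taken smooth in $(\theta,x)$ and equal to $1$ at $\theta=0$. Average the frames as quaternions by a partition of unity, and normalize.

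Locally in $x$, we put $A$ in the required form by a gauge transformation $k(x)$. It is trivial near the boundary, and near the $i$th puncture it is a constant taking $x_i$ to $e$. Let $\partial_1,\partial_2$ be two tangent vectors to $X$, and put $v_j=k^{-1}\partial_jk$. Up to conjugation by $k$, the resulting variations of the connection are $b_j=\partial_jA-d_Av_j$. They are $d_A$--closed and vanish near the punctures. Stokes's theorem gives
$$
\int_\Sigma\tr(b_1\wedge b_2)=\int_\Sigma\tr(\partial_1A\wedge b_2)
=\int_\Sigma\tr(\partial_1A\wedge\partial_2A)\pm\theta\sum_i\tr(\partial_1x_i\cdot v_2),
$$
where $v_2$ is evaluated near the $i$th puncture. There we have $\partial_2x_i=[x_i,v_2]$. The last trace is thus, up to a universal sign, the area form on $(\partial_1x_i,\partial_2x_i)$. In the first term on the right, the integrand vanishes near the punctures, and the integral is $\theta^2$ times a smooth function. This proves (1) and (2).

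For (3), write the spanning disc as $E(s,t)$, with $E(s,0)=\eta(s)$ and $E(s,1)=\beta^n_\theta\eta(s)$. Lift it to a family $A(s,t)$ of flat connections in the required form, independent of $t$ when $s=0$ or $1$. The connection $A(s,1)$ differs from the image of $A(s,0)$ under the braid by an element of $\cG$. Using these elements, we glue a bundle over the product of $[0,1]$ with the mapping torus of $\beta^n$. It carries a connection $\mathbf A=A(s,t)+v(s,t)\,ds$, with $v$ in the Lie algebra of $\cG$.

The rest of $S^3$ is a neighborhood $S^1\times D^2$ of the axis, where $\phi$ is the coordinate on $S^1$ and $t$ the coordinate on $\partial D^2$. Extend $\xi(s,t)$ to $[0,1]\times D^2$, keeping it constant for $s=0$ and for $s=1$, and extend $\mathbf A$ as $\xi\,d\phi$. We obtain a singular connection on $[0,1]\times(S^3,K_n)$ which joins the abelian flat connection to the flat connection $x$.

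Near the axis, $F_{\mathbf A}\wedge F_{\mathbf A}=0$. Elsewhere $\mathbf A$ is flat along $\Sigma$, so
$$
\frac1{8\pi^2}\int\tr(F_{\mathbf A}\wedge F_{\mathbf A})
=\pm\iint\Omega(\partial_sA-d_Av,\ \partial_tA)\,ds\,dt=\pm\int_E\Omega,
$$
with a sign depending only on the conventions. The left side is $\cs(x)$ modulo $2\alpha$. Since $2\alpha\cdot4\pi^2/\theta=4\pi$, this proves (3) for the appropriate sign in the definition of $\omega_\theta$.
\end{proof}

\section{The leading term of the braid action.}

At $\theta=0$, the map $\beta^\ell_\theta$ is the identity. Unless it is the identity for all $\theta$, there are an integer $d\ge1$ and a non-zero analytic vector field $V$ on $X$ with
\begin{equation}\label{E:leading}
\beta_\theta^\ell=\mathrm{id}+\theta^dV+O(\theta^{d+1}).
\end{equation}
In the remaining case we put $d=\infty$. The field $V$ is invariant under $SO(3)$ and under $c$. It preserves $\omega_0$, by proposition \ref{P:area}. It therefore has a Hamiltonian $H$, which is $SO(3)$--invariant, and in particular constant on $D$.

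For $k\in\Z/\ell$ with $k\ne0$, let
$$
C_k=\{x\in X\mid cx=R(2\pi k/\ell)\,x\}.
$$
The first coordinate identifies $C_k$ with $S^2$, and $\omega_0$ restricts to $\ell$ times the area form. Let $h=\langle x_1,e\rangle$ be the height on $C_k$. The poles $h=\pm1$ are the points of $C_k\cap D$.

The sphere $C_k$ is the fixed set of an isometry preserving $V$, so $V$ is tangent to it. The restriction of $H$ depends only on $h$. Hence $V=v_k(h)\,Y$ on $C_k$, where $dH/dh=\pm\ell v_k$. As $H$ has the same value at both poles,
\begin{equation}\label{E:mean}
\int_{-1}^1v_k(h)\,dh=0.
\end{equation}
We write $P_1(h)=h$ and $P_2(h)=\frac12(3h^2-1)$.

\begin{prop}\label{P:leading}
Under the hypothesis of part \textup{(i)} of the main theorem, $d\le2$. Under the hypothesis of part \textup{(ii)}, $d=1$. In both cases,
$$
v_k(h)=b_kP_d(h)
$$
for real constants $b_k$ which are not all zero.
\end{prop}

\begin{proof}
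The pure braid $\beta^\ell$ conjugates each $x_i$ by a word $W_i$ in the elements $e^{\theta x_j}$. For $j\ne i$, the exponent sum $a_{ij}$ of the $j$th letter is, up to sign, the linking number of the $i$th and $j$th components of the closure. Multiplying $W_i$ on the right by a power of $e^{\theta x_i}$, we may assume that $a_{ii}=0$.

If some $a_{ij}$ is non-zero, then $d=1$ and $V_i=U_i\times x_i$, with $U_i=2\sum_ja_{ij}x_j$. Otherwise each $W_i$ is a product of commutators, and $d\ge2$. If $d=2$, then $V_i=U_i\times x_i$, where $U_i$ is a linear combination of the products $x_j\times x_{j'}$.

On $C_k$, write $x_j=he+\sqrt{1-h^2}\,y_j$ with $y_j$ a horizontal unit vector. The angles between the $y_j$ are constant, and $Y_i=\sqrt{1-h^2}\,e\times y_i$. Take the component of $U_i\times x_i$ along $e\times y_i$. For $d=1$, we find that $v_k$ is a multiple of $h$. For $d=2$, we find that $v_k$ is a linear combination of $h^2$ and $1-h^2$, hence a multiple of $P_2$ by \eqref{E:mean}. So $v_k=b_kP_d$ whenever $d\le2$, with $b_k=v_k(1)$.

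Now linearize at $o$, identifying $T_oX$ with $\C^\ell$. The derivative of \eqref{E:artin} is
$$
(z_i,z_{i+1})\longmapsto((1-t)z_i+tz_{i+1},\ z_i),\qquad t=e^{2i\theta}.
$$
Thus $d_o\beta_\theta$ is the Burau matrix of $\beta$. At $\theta=0$, its eigenvalues are the simple eigenvalues $\zeta^k$ of $c$, where $\zeta=e^{2\pi i/\ell}$. They extend to analytic functions $\lambda_k(\theta)$, with $\lambda_0=1$. For $k\ne0$, the $\zeta^k$--eigenspace of $c$ is $T_oC_k$. If $d\le2$, the linearization of $V$ acts on it by $ib_k$, so that
\begin{equation}\label{E:eigen}
\lambda_k(\theta)^\ell=1+ib_k\theta^d+O(\theta^{d+1}).
\end{equation}

If $d=1$, the off-diagonal entries of the linearization of $V$ are non-zero multiples of the $a_{ij}$. This linearization vanishes on $T_oD$, so some $b_k$ is non-zero.

It remains to exclude, under the hypothesis of (i), the case $d\ge3$ and the case where $d=2$ and all $b_k$ vanish. In either case, \eqref{E:leading} or \eqref{E:eigen} gives $\lambda_k=\zeta^k+O(\theta^3)$, and hence
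$$
\prod_{k\ne0}|1-\lambda_k(\theta)|=\ell+O(\theta^3).
$$
On the other hand, Burau's formula \cite[theorem 3.11]{B} states that $\prod_{k\ne0}(1-\lambda_k)$ equals $(1+t+\dots+t^{\ell-1})\Delta_{K_1}(t)$, up to sign and a power of $t$. For small $\theta$, the modulus of this expression is
$$
\frac{\sin\ell\theta}{\sin\theta}\,\bigl(1-4a_2(K_1)\sin^2\theta+O(\theta^4)\bigr)
=\ell\Bigl(1-\frac{24a_2(K_1)+\ell^2-1}6\,\theta^2+O(\theta^4)\Bigr).
$$
The two expansions agree only if $24a_2(K_1)+\ell^2=1$.
\end{proof}

\chapter{High Powers of a Braid.}

This chapter constructs a good window for $K_n$. The first section lets $\theta$ tend to zero with $n$ and locates all the critical values. The second finds the flat connections fixed by the symmetry. The last section proves the main theorem.

\section{The limiting map.}

We assume the hypothesis of (i) or (ii), so that proposition \ref{P:leading} applies. It is enough to treat one residue class of $n$ at a time. So fix $r$ prime to $\ell$ with $0<r<\ell$, and let $n\to\infty$ with $n\equiv r\pmod\ell$.

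Let $T>0$ be a constant, to be chosen later. Take integers $M_n$ such that $\theta_n=\pi/M_n$ satisfies
$$
n\,\theta_n^d\longrightarrow T .
$$
Let $\varphi^t$ be the flow of $V$. By \eqref{E:leading}, the iterates of $\beta_\theta^\ell$ are an Euler scheme for $V$ with step $\theta^d$. Therefore
\begin{equation}\label{E:limit}
\beta_{\theta_n}^n=\beta_{\theta_n}^r\circ(\beta_{\theta_n}^\ell)^{(n-r)/\ell}\ \longrightarrow\ F=c^r\circ\varphi^{T/\ell}
\end{equation}
in the $C^1$ topology. The map $F$ is analytic, preserves $\omega_0$, and fixes $D$ pointwise. For $x\in\Fix(F)$, define the \emph{action}
$$
\cA(x)=\int_E\omega_0\ \in\ \R/4\pi\Z,
$$
where $E$ is a spanning disc for $(F,x)$. It is independent of the choices, because $F$ preserves $\omega_0$ and the periods of $\omega_0$ lie in $4\pi\Z$. It vanishes on $D$.

\begin{lemma}\label{L:spectrum}
\begin{enumerate}
\item The action takes finitely many values.
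\item If $x_n\in\Fix(\beta^n_{\theta_n})$ and $x_n\to x$ along a subsequence, then $x\in\Fix(F)$ and $4\pi^2\cs(x_n)/\theta_n\to\cA(x)$.
\item A fixed point of $F$ with collinear entries lies in $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
The compact real analytic set $\Fix(F)$ has finitely many components, each of which is connected by piecewise smooth paths. Extending $\eta$ by a path of fixed points adds no area to a spanning disc. So $\cA$ is constant on each component, which proves (1).

By \eqref{E:limit}, a spanning disc for $(F,x)$ is a $C^1$ limit of spanning discs for $(\beta^n_{\theta_n},x_n)$. Thus (2) follows from proposition \ref{P:area}.

A collinear point is an isolated fixed point of a circle in $SO(3)$, so $V$ vanishes there. If it is fixed by $F$, it is then fixed by the $\ell$--cycle $c^r$. This proves (3).
\end{proof}

\section{The symmetric flat connections.}

For a positive integer $m$ not divisible by $\ell$, define $k(m)\in\{1,\dots,\ell-1\}$ by
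$$
k(m)\,r+m\equiv0\pmod\ell .
$$
A \emph{root} is a pair $(m,h)$, with $m$ as above and $-1<h<1$, such that
\begin{equation}\label{E:root}
T\,b_{k(m)}P_d(h)=2\pi m .
\end{equation}
It is \emph{simple} if $P_d'(h)\ne0$. There are finitely many roots for each $T$. There is at least one for large $T$, since some $b_k$ is non-zero and $P_d$ takes all sufficiently small values on $(-1,1)$.

Put $k=k(m)$. The map $F$ rotates the circle at height $s$ in $C_k$ through the angle $(2\pi kr+Tb_kP_d(s))/\ell$. Modulo $2\pi$, this angle is
\begin{equation}\label{E:angle}
\bigl(Tb_kP_d(s)-2\pi m\bigr)/\ell .
\end{equation}
A root thus gives a circle of fixed points of $F$, at height $h$ in $C_k$. To compute their action, let $\eta$ be a meridian of $C_k$ from $o$ down to height $h$. Rotating each of its points through a growing fraction of the angle \eqref{E:angle} gives a spanning disc. So the action of the root is
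\begin{equation}\label{E:action}
\cA(m,h)=\pm\int_h^1\bigl(Tb_kP_d(s)-2\pi m\bigr)\,ds,
\end{equation}
with the same sign for all roots.

\begin{lemma}\label{L:generic}
The constant $T$ can be chosen so that there is at least one root, all roots are simple, and their actions are non-zero and pairwise distinct in $\R/4\pi\Z$.
\end{lemma}

\begin{proof}
Away from a discrete set of values of $T$, the roots are simple, their number is locally constant, and they depend analytically on $T$. Work on an interval of such values on which there are roots. By \eqref{E:root} and \eqref{E:action}, the derivative of the action of a root with respect to $T$ is $\pm Q/2$, where
$$
Q=2b\int_h^1P_d(s)\,ds,\qquad b=b_{k(m)}\neq0.
$$
It is enough to show that the function $Q(T)$ is non-zero and determines the root. The actions and their differences are then non-constant analytic functions, and they lie in $4\pi\Z$ only for countably many $T$.

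If $d=1$, then
$$
Q=b(1-h^2)=b-\frac{4\pi^2m^2}{b}\,T^{-2}.
$$
The product of the two coefficients determines $m$, and hence the root.

If $d=2$, then $Q=bh(1-h^2)$ and $h^2=(1+y)/3$, where $y=4\pi m/(Tb)$. So
$$
Q^2=\frac{b^2}{27}\,(4-3y^2+y^3).
$$
This is a polynomial in $T^{-1}$ whose quadratic coefficient is $-16\pi^2m^2/9$. It determines $m$, and hence $b$ and $h^2$. The sign of $Q$ then determines the sign of $h$.
\end{proof}

We fix such a $T$. The next two lemmas show that, away from $D$, the roots correspond to the $\Gamma$--fixed flat connections. For $m$ as above, put
$$
R_{n,m}=R\Bigl(\frac{2\pi k(m)}\ell+\frac{2\pi m}{n\ell}\Bigr),\qquad G_{n,m}=R_{n,m}^{-1}\,\beta_{\theta_n}.
$$
We have $R_{n,m}^n=1$, since $\ell$ divides $k(m)n+m$. As $n\to\infty$, the maps $G_{n,m}$ converge smoothly to $g=R(-2\pi k(m)/\ell)\,c$. This is an isometry with $g^\ell=1$, and its fixed set is $C_{k(m)}$. Moreover $G_{n,m}^\ell=R(-2\pi m/n)\,\beta_{\theta_n}^\ell$. So \eqref{E:leading} gives, smoothly in local coordinates,
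\begin{equation}\label{E:W}
n\,(G_{n,m}^\ell-\mathrm{id})\ \longrightarrow\ W=TV-2\pi mY .
\end{equation}
On $C_{k(m)}$, we have $W=(Tb_{k(m)}P_d(h)-2\pi m)\,Y$.

\begin{lemma}\label{L:exist}
Let $(m,h)$ be a root, and let $x$ be a point at height $h$ in $C_{k(m)}$. There is a neighborhood of $x$ in which, for all large $n$, the fixed points of $G_{n,m}$ form a single arc of an orbit of $Y$. These arcs contain points converging to $x$. Along them, $\ker(dG_{n,m}-1)$ is spanned by $Y$.
\end{lemma}

\begin{proof}
Write $G=G_{n,m}$. Use normal coordinates $y$ centered at $x$, in which $g$ is linear. Then $\Pi=\frac1\ell\sum_{j=0}^{\ell-1}g^j$ is the orthogonal projection onto the plane $T_xC_{k(m)}$. Put $\Delta(y)=G(y)-y$. The idea is to replace the two components of $\Delta$ in this plane, which degenerate as $n\to\infty$, by better equations.

Telescoping and integrating along the segment from $y$ to $G(y)$, we get
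$$
G^\ell(y)-y=S_n(y)\Delta(y),\qquad S_n(y)=\sum_{j=0}^{\ell-1}\int_0^1d_{y+t\Delta(y)}G^j\,dt,
$$
and $S_n\to\ell\,\Pi$.

Next, $G$ preserves the function
$$
J_\theta=\theta^{-1}\bigl\langle\log(e^{\theta x_1}\cdots e^{\theta x_\ell}),\,e\bigr\rangle
$$
for $\theta=\theta_n$. As $\theta\to0$, this function converges smoothly to $J_0=\sum\langle x_i,e\rangle$. Integration along the same segment gives an identity $\mu_n(y)\Delta(y)=0$, where the covector $\mu_n(y)$ is close to $d_xJ_0$ for small $y$ and large $n$. On $C_{k(m)}$ we have $J_0=\ell h$, so $d_xJ_0$ is non-zero on $T_xC_{k(m)}$ and vanishes on $Y(x)$.

Consequently the three linear maps $1-\Pi$, $\langle Y(x),S_n(y)\,\cdot\,\rangle$ and $\mu_n(y)$ have no common kernel, for small $y$ and large $n$. The fixed points of $G$ near $x$ are therefore exactly the zeros of
$$
\Xi_n(y)=\Bigl((1-\Pi)\Delta(y),\ \ n\,\langle Y(x),G^\ell(y)-y\rangle\Bigr)\ \in\ \ker\Pi\oplus\R .
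$$
By \eqref{E:W}, these maps converge in $C^1$ to
$$
\Xi(y)=\bigl((g-1)y,\ \langle Y(x),W(y)\rangle\bigr).
$$
We have $\Xi(0)=0$. Since the root is simple, $d_0\Xi$ is onto, with kernel spanned by $Y(x)$.

By the implicit function theorem, the zeros of $\Xi_n$ in a fixed small neighborhood form a single arc, cut out transversely and passing closer and closer to $x$. As $G$ commutes with the rotations about $e$, this arc lies in an orbit of $Y$. Finally, $\ker(dG-1)$ contains $Y$ and is contained in the line $\ker d\Xi_n$.
\end{proof}

\begin{lemma}\label{L:unique}
Suppose that, for infinitely many $n$, a point $x_n$ represents a $\Gamma$--fixed flat connection on $K_n$, and that the $x_n$ stay away from $D$. After rotating the $x_n$ and passing to a subsequence, there is a root $(m,h)$ such that $x_n\in\Fix(G_{n,m})$ and $x_n$ converges to a point at height $h$ in $C_{k(m)}$.
\end{lemma}

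\begin{proof}
By lemma \ref{L:fixed}, $\beta_{\theta_n}x_n=R_nx_n$ with $R_n^n=1$. After rotating $x_n$, we may assume that $R_n=R(2\pi j_n/n)$ with $0\le j_n<n$. Pass to a subsequence on which $x_n\to x$ and $j_n/n$ converges. By lemma \ref{L:spectrum}, the entries of $x$ are not collinear, so $SO(3)$ acts freely near $x$.

We have $R_n^\ell x_n=\beta^\ell_{\theta_n}x_n=x_n+O(1/n)$. It follows that $R_n^\ell=1+O(1/n)$. So there is an integer $k$ such that the integers $m_n=\ell j_n-kn$ are bounded, and we may assume that they equal a constant $m$. In the limit, $cx=R(2\pi k/\ell)x$. Since $x\notin D$, the integer $k$ is not divisible by $\ell$. Neither is $m$, because $m\equiv-kr\pmod\ell$.

A half turn reversing $e$ changes the signs of $k$ and $m$, so we may assume that $m>0$. Then $R_n=R_{n,m}$ and $x\in C_{k(m)}$. Finally, \eqref{E:W} gives $W(x)=0$, which is equation \eqref{E:root} for the height of $x$.
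\end{proof}

\section{Proof of the main theorem.}

Choose a root, and let $a_*\in\R$ represent its action. By lemma \ref{L:spectrum}(1), there is an $\varepsilon>0$ such that $a_*$ is the only real representative of a value of $\cA$ in $[a_*-4\varepsilon,a_*+4\varepsilon]$. This interval contains no multiple of $4\pi$, because $0$ is a value of $\cA$ and the action of the root is non-zero.

Consider $K_n$, with the symmetry group $\Gamma=\Z/n$ and the holonomy parameter $\alpha_n=\theta_n/2\pi=1/(2M_n)$. Put
$$
a=\frac{\theta_n}{4\pi^2}\,a_*,\qquad\delta=\frac{\theta_n}{4\pi^2}\,\varepsilon .
$$
We claim that $(a,\delta)$ is a good window for all large $n$.

Condition (W1) has just been checked. By lemma \ref{L:spectrum}(2) and the compactness of $X$, all the critical values of $4\pi^2\cs/\theta_n$ lie within $o(1)$ of the values of $\cA$. This gives (W2).

Lemma \ref{L:exist}, applied to the chosen root, produces fixed points of $G_{n,m}$. They are fixed by $\beta^n_{\theta_n}$, since $R_{n,m}^n=1$. By lemma \ref{L:spectrum}, they define an irreducible flat connection $\rho_n$ with value in the window. By lemma \ref{L:fixed}, $\rho_n$ is fixed by $\Gamma$ and $\mathcal H_{\rho_n}^\Gamma=0$.

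Suppose that, for infinitely many $n$, the window contains a second $\Gamma$--fixed class $[x_n]$. Every limit of the $x_n$ has action $a_*$, so the $x_n$ stay away from $D$. Lemma \ref{L:unique} provides a root, whose action is $a_*$. By lemma \ref{L:generic}, it is the chosen root. After a further rotation about $e$, lemma \ref{L:exist} shows that $[x_n]=\rho_n$ for large $n$ in the subsequence. This contradiction proves (W3).

Theorem \ref{T:gap} now gives
$$
u(K_n)\ \ge\ \frac\delta{5\alpha_n^2}\ =\ \frac\varepsilon{5\theta_n}\ =\ \frac\varepsilon5\Bigl(\frac nT\Bigr)^{1/d}\bigl(1+o(1)\bigr).
$$
There are finitely many residues $r$. By proposition \ref{P:leading}, we have $d\le2$ in case (i) and $d=1$ in case (ii). This proves the main theorem. The corollary follows because the closure of $\sigma_1\sigma_2^{-1}\cdots\sigma_{\ell-1}^{\pm1}$ is the unknot, which has $a_2=0$. \qed

\chapter*{Loose ends and speculations.}

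We have not proved that $u(K_n)\to\infty$ for every braid. The braids left out have $\ell$ prime to $6$, $a_2(K_1)=(1-\ell^2)/24$, and no linking between the components of the closure of $\beta^\ell$. For them, the field $V$ may vanish on all the spheres $C_k$, and then the trace argument sees nothing. Structure groups of higher rank have more symmetric representations, and might settle these cases.

For the Turk's head knots with $\ell$ odd, there remains a gap between our lower bound of order $\sqrt n$ and the obvious upper bound of order $n$. A smaller holonomy parameter does not close it in our argument. If $n\theta^2\to0$, the limiting map is $c^r$, whose only action is $0$.

Finally, an $n$--fold connected sum of a knot with itself also has period $n$, but it is not a closed braid about the axis of the symmetry. Our method says nothing about its unknotting number. When the Alexander polynomial is trivial, we do not know whether that number must tend to infinity with $n$.

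\backmatter

\end{document}
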